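\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{OQ}[theorem]{Question}

\title{Decompositions of the Boolean lattice into chains of prescribed sizes:\\ F\"uredi's conjecture for large $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M=\binom{n}{\lfloor n/2\rfloor}$. A conjecture of Griggs describes the possible sizes of the chains in a chain partition of the Boolean lattice $2^{[n]}$ by a system of inequalities. We prove that, for large $n$, a list of $M$ sizes is attained whenever the relevant inequalities hold with a margin of a constant per chain. The chains can be chosen rank-symmetric if their sizes have the right parity.

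There are two main applications, both for all sufficiently large $n$. First, $2^{[n]}$ has a partition into $M$ chains whose sizes differ by at most $1$, and a partition into $M$ rank-symmetric chains whose sizes differ by at most $2$. These statements were conjectured by F\"uredi and by Tomon, respectively. Second, every list of positive integers that are at most $2^n/M$ and sum to $2^n$ is the list of sizes of a chain partition. This gives the asymptotically sharp threshold in a theorem of Lonc, and proves its rank-symmetric version, also conjectured by Tomon.
\end{abstract}

\section{Introduction}

We begin with notation. The \emph{Boolean lattice} $2^{[n]}$ consists of the subsets of $[n]=\{1,\dots,n\}$, with inclusion as the partial order. Its \emph{levels} are the families $[n]^{(r)}$ of $r$-element sets, and $[n]^{(\geq r)}$, $[n]^{(\leq r)}$ denote the obvious unions of levels. A chain is \emph{rank-symmetric} if the set of sizes of its members is invariant under $r\mapsto n-r$. It is \emph{symmetric} if these sizes are also consecutive. A bipartite graph with classes $A,B$ is a \emph{normalized matching graph} if every $X\subset A$ has at least $|X||B|/|A|$ neighbours. Throughout,
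$$M=\binom{n}{\lfloor n/2\rfloor},\qquad s=\frac{2^n}{M}=(1+o(1))\sqrt{\frac{\pi n}{2}}.$$
For a finite list $\mu=(\mu_i)$ of positive integers and a real $t\geq0$, put
$$D_\mu(t)=\sum_i(\mu_i-t)_+,\qquad\text{where } x_+=\max\{x,0\}.$$

\bigskip

Every chain partition of $2^{[n]}$ has at least $M$ chains, and de Bruijn, Tengbergen and Kruyswijk \cite{BTK} found one that consists of $M$ symmetric chains. Let $\sigma$ be the list of their sizes. The union of the $t$ largest levels meets each chain in at most $t$ sets. It follows that the list $\mu$ of sizes in any chain partition satisfies $D_\mu\leq D_\sigma$, that is, $\sigma$ dominates $\mu$. Griggs \cite{Griggs88} conjectured that, conversely, every list with sum $2^n$ that is dominated by $\sigma$ comes from a chain partition.

Our main result proves this for lists of length $M$ when the inequalities hold with a margin of $O(M)$. For comparison, $D_\sigma(t)$ has order $\sqrt n\,M$ when $t=O(\sqrt n)$.

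\begin{theorem}\label{main}
There are absolute constants $\kappa$ and $n_0$ with the following property. Let $n\geq n_0$, and let $\mu_1\geq\dots\geq\mu_M$ be positive integers with sum $2^n$ such that
\begin{equation}\label{margin}
D_\mu(t)\leq D_\sigma(t)-\kappa M\qquad\text{for all } t\in[\mu_M,\mu_1].
\end{equation}
Then $2^{[n]}$ can be partitioned into chains of sizes $\mu_1,\dots,\mu_M$. If $\mu_i\equiv n+1\pmod 2$ for every $i$, then all the chains can be chosen rank-symmetric.
\end{theorem}

Our first application concerns the most uniform lists. The following two conjectures are due to F\"uredi \cite{Furedi} and Tomon \cite{TomonSym}, respectively.

\begin{conjecture}\label{conjF}
For every $n$, there is a partition of $2^{[n]}$ into $M$ chains, each of size $\lfloor s\rfloor$ or $\lceil s\rceil$.
\end{conjecture}

\begin{conjecture}\label{conjT}
For every $n$, there is a partition of $2^{[n]}$ into $M$ rank-symmetric chains whose sizes differ by at most $2$.
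\end{conjecture}

Hsu, Logan, Shahriari and Towse \cite{HLST1,HLST2} found $M$ chains of sizes between $\sqrt n/2+O(1)$ and $O(\sqrt{n\log n})$. Tomon obtained sizes between $0.8\sqrt n$ and $O(\sqrt n)$, first for arbitrary chains \cite{TomonF} and then for rank-symmetric ones \cite{TomonSym}. To our knowledge, the strongest earlier result on Conjecture \ref{conjF} is that of Sudakov, Tomon and Wagner \cite{STW}. In their partition, all but an $n^{-1/8+o(1)}$ proportion of the $M$ chains have size $s(1+O(n^{-1/16}))$. We remove both the error term and the exceptional chains.

\begin{theorem}\label{uniform}
Conjectures \ref{conjF} and \ref{conjT} hold for all sufficiently large $n$.
\end{theorem}

Theorem \ref{main} also shows that, for partitions into $M$ chains, the conjecture of Griggs holds up to a bounded average error.

\begin{corollary}\label{approx}
If $\mu_1,\dots,\mu_M$ are positive integers with sum $2^n$ and $D_\mu\leq D_\sigma$, then $2^{[n]}$ has a chain partition $C_1,\dots,C_M$ with $\sum_i\big||C_i|-\mu_i\big|=O(M)$.
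\end{corollary}

\bigskip

Our second application concerns shorter chains. Lonc \cite{Lonc} proved that if $n$ is large in terms of $h$, then $2^{[n]}$ has a chain partition in which all chains but at most one have size $h$. Tomon \cite{TomonL} showed that the threshold for $n$ has order $h^2$. In \cite{TomonSym} he conjectured that, for large odd $n$, the same holds with rank-symmetric chains of size $2h$. We prove the following.

\begin{theorem}\label{short}
Let $n$ be sufficiently large. Every list of positive integers that are at most $s$ and sum to $2^n$ is the list of sizes of a chain partition of $2^{[n]}$. If $n$ is odd and all the integers are even, then the chains can be chosen rank-symmetric.
\end{theorem}

If $h\geq s+1$ and $n$ is large, then a partition as in Lonc's theorem would have at most $2^n/h+1<M$ chains, which is impossible. So the threshold in Lonc's theorem is $(2/\pi+o(1))h^2$. Likewise, the rank-symmetric version is true, with threshold $(8/\pi+o(1))h^2$.

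\section{The proof of Theorem \ref{main}}

We first construct symmetric chains such that those of any given size are evenly distributed in every level. We then cut segments off the long chains and attach them to the short ones, always jumping over more than a hundred levels. Across such a jump, any two large and evenly distributed families of the same size have a perfect matching. This reduces the theorem to a numerical problem, which we solve greedily.

Attaching randomly chosen pieces of the outer levels to short chains is also the strategy of \cite{STW}. We obtain the even distribution by applying randomized pipage rounding \cite{AS,GKPS,CVZ} to the poset constructed in \cite{TomonSym}.

\bigskip

Assume throughout that $n$ is sufficiently large. We make no attempt to optimize the constants, and set
$$d=50,\qquad L=2d+2,\qquad \kappa=40L,\qquad \eta=n^{-22},\qquad \Lambda=\lceil n^{-17}M\rceil.$$
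Let $\varepsilon=1$ if $n$ is even and $\varepsilon=0$ if $n$ is odd. For $1\leq i\leq\lfloor n/2\rfloor+1$, let
$$A_i=[n]^{(\lceil n/2\rceil+i-1)},\qquad B_i=[n]^{(\lfloor n/2\rfloor-i+1)},\qquad a_i=|A_i|=|B_i|.$$
Thus $a_1=M$, and $A_1=B_1$ if $n$ is even. The ratio of consecutive binomial coefficients gives $a_i-a_{i+1}\geq a_i/n$. Let $K$ be the largest index with $a_K\geq n^{-10}M$. Then $K=O(\sqrt{n\log n})$ by Chernoff's bound, and
$$F:=\sum_{\ell>K}a_\ell\leq n^{-9}M.$$

A \emph{column} of \emph{height} $j\leq K$ is a symmetric chain $c$ that meets exactly the levels $B_j,\dots,B_1,A_1,\dots,A_j$. We write $h(c)=j$, so that $|c|=2h(c)-\varepsilon$. The \emph{trace} of a set of columns on a level is the family of their members in that level.

Let $[n]^{(r)}$ be one of the levels $A_i,B_i$ with $i\leq K$. A \emph{test} in this level is the family of all $r$-sets comparable with a fixed set of size $r-d$ or $r+d$. Each level has at most $2^n$ tests, and each test has at least $n^{49}$ members. A family $X\subset[n]^{(r)}$ of density $\delta=|X|/\binom nr$ is \emph{$\rho$-even} if
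$$\left|\frac{|X\cap T|}{|T|}-\delta\right|\leq\rho\delta+\eta\qquad\text{for every test }T\text{ in }[n]^{(r)}.$$
A set of columns of the same height is \emph{$\rho$-even} if all its traces are.

\bigskip

We use the main result of \cite{TomonSym} in the following form.

\begin{theorem}[Tomon]\label{tomon}
There are a bijection $p:[n]^{(\geq n/2)}\to[n]^{(\leq n/2)}$ and a partial order $<$ on $[n]^{(\geq n/2)}$, contained in the inclusion order, with these two properties. For every $<$-chain $C$, the family $C\cup p(C)$ is a rank-symmetric chain. For every $i$, the graph of $<$ between $A_i$ and $A_{i+1}$ is a normalized matching graph.
\end{theorem}

In particular, $p(A_i)=B_i$. The next proposition is a special case of known results on dependent rounding \cite{CVZ}. We include the short proof.

\begin{prop}\label{rounding}
Let $G$ be a normalized matching graph with classes $A,B$, and suppose that $\theta=|B|/|A|\leq1$. There is a random matching covering $B$ such that the set $X\subset A$ of covered vertices satisfies
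$$\mathbb P\big(\big||X\cap S|-\theta|S|\big|>u\big)\leq2e^{-2u^2/|S|}$$
for every nonempty $S\subset A$ and every $u>0$.
\end{prop}

\textbf{Proof.} By the max-flow min-cut theorem, there are nonnegative edge weights with sum $1$ at each vertex of $B$ and sum $\theta$ at each vertex of $A$. Write $w(a)$ for the sum at $a\in A$. We modify the weights, keeping the sums on $B$ equal to $1$ and the sums on $A$ at most $1$.

As long as some weight is not an integer, choose a cycle in the graph of nonintegral edges, or a maximal path if there is no cycle. A vertex of $B$ cannot have exactly one nonintegral edge, so such a path has both ends in $A$. The sum at either end equals the weight of the path edge there. Alternately add and subtract $\xi$ along the cycle or path. The values of $\xi$ that keep the weights in $[0,1]$ form an interval with $0$ in its interior. Let $\xi$ be a random endpoint of this interval, with mean $0$. This makes at least one more weight integral, so the process ends with a matching covering $B$.

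In each step, either no $w(a)$ changes, or one changes by $\xi$ and another by $-\xi$. Hence, for every real $z$, the product $\prod_{a\in S}(1+(e^z-1)w(a))$ is a concave function of $\xi$, and its expectation does not increase. Therefore
$$\mathbb E\,e^{z|X\cap S|}\leq(1+(e^z-1)\theta)^{|S|}.$$
The right side is the moment generating function of a binomial variable, and the usual proof of Hoeffding's inequality \cite{Hoeffding} gives the claim. \hfill$\Box$

\begin{prop}\label{columns}
The family $\bigcup_{i\leq K}(A_i\cup B_i)$ has a partition into $M$ columns such that, for each $j\leq K$, the set $\mathcal C_j$ of columns of height $j$ is $0$-even.
\end{prop}

\textbf{Proof.} For $j=1,\dots,K-1$ in turn, we choose a matching of $A_{j+1}$ into $A_j$ in the order $<$ of Theorem \ref{tomon}. These matchings form $M$ chains $C$, and the columns are the families $C\cup p(C)$.

For a test $T$ in $A_i$ or $B_i$ and for $i\leq j\leq K$, let $N_j(T)$ count the columns of height at least $j$ that meet $T$. Then $N_i(T)=|T|$. When the matching of $A_{j+1}$ is to be chosen, the members of $A_j$ in these $N_j(T)$ columns form an already determined set of size at most $|T|$. By Proposition \ref{rounding}, the inequality
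$$\left|N_{j+1}(T)-\frac{a_{j+1}}{a_j}N_j(T)\right|\leq n\sqrt{|T|}$$
fails with probability at most $2e^{-2n^2}$. There are at most $n2^n$ tests, so we can choose the matching to satisfy all these inequalities. By induction,
$$\left|N_j(T)-\frac{a_j}{a_i}|T|\right|\leq Kn\sqrt{|T|}\leq\frac{\eta}{2}|T|.$$
For $j<K$, we have $|\mathcal C_j|=a_j-a_{j+1}$, and exactly $N_j(T)-N_{j+1}(T)$ of these columns meet $T$. For $j=K$, the corresponding numbers are $a_K$ and $N_K(T)$. The proposition follows. \hfill$\Box$

\bigskip

Fix such a partition. Note that $|\mathcal C_j|\geq a_j/n\geq n^{-11}M$ for every $j\leq K$. Evenness passes to random subsets.

\begin{prop}\label{sampling}
For $j\leq K$, let $\mathcal D_j\subset\mathcal C_j$ be $\rho$-even with $|\mathcal D_j|\geq n^{-12}M$. Let $\pi$ be a uniformly random height-preserving permutation of $\mathcal D=\bigcup_j\mathcal D_j$. Fix $i\leq K$ and a set $\mathcal X\subset\mathcal D$ of columns of height at least $i$. With probability at least $1-e^{-n^2}$, the traces of $\pi(\mathcal X)$ on $A_i$ and $B_i$ are $(\rho+n^{-10})$-even.
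\end{prop}

\textbf{Proof.} Let $T$ be a test in $A_i$ or $B_i$. For $j\geq i$, we have $\eta\leq n^{-10}|\mathcal D_j|/a_i$. So the number of columns of $\mathcal D_j$ meeting $T$ is $|\mathcal D_j||T|/a_i$, up to a relative error $\rho+n^{-10}$. Hence the expected number of columns of $\pi(\mathcal X)$ meeting $T$ is $|\mathcal X||T|/a_i$, up to the same relative error.

The contribution of each height is hypergeometric, and can be viewed as coming from a sample of size at most $|T|$. By Hoeffding's inequality \cite{Hoeffding}, it differs from its mean by more than $n\sqrt{|T|}$ with probability at most $2e^{-2n^2}$. As $Kn\sqrt{|T|}\leq\eta|T|$, a union bound over the tests and heights completes the proof. \hfill$\Box$

\bigskip

Write $\lambda_U$ for the uniform distribution on a family $U$, and $\lambda_r$ for the uniform distribution on $[n]^{(r)}$. For probability distributions on $2^{[n]}$, write $\alpha\preceq\beta$ if $\alpha(\mathcal F)\leq\beta(\mathcal F)$ for every up-set $\mathcal F$. By the max-flow min-cut theorem, this holds if and only if $\alpha$ and $\beta$ have a coupling $(x,y)$ with $x\subset y$. Clearly $\preceq$ is transitive and $\lambda_r\preceq\lambda_{r+1}$.

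\begin{prop}\label{domination}
Let $U\subset\bigcup_{i\leq K}(A_i\cup B_i)$ have at least $\Lambda$ members, and suppose that its intersection with each of these levels is $n^{-2}$-even. Let $n/3\leq r\leq2n/3$.
\begin{description}
\item[(i)] If all members of $U$ have size at most $r$, then $\lambda_U\preceq\lambda_{r+d+1}$.
\item[(ii)] If all members of $U$ have size at least $r$, then $\lambda_{r-d-1}\preceq\lambda_U$.
\end{description}
\end{prop}

\textbf{Proof.} By taking complements, it is enough to prove (i). Put $k=r+d$. We first show, by the standard random path argument, that every up-set $\mathcal F$ with $\lambda_k(\mathcal F)=\gamma$ satisfies
\begin{equation}\label{expansion}
\lambda_{k+1}(\mathcal F)\geq\gamma+\frac1n\min\{\gamma,1-\gamma\}.
\end{equation}
Choose two independent uniform $k$-sets $x,y$. Pass from $x$ to $y$ by exchanging the elements of $x\setminus y$ for those of $y\setminus x$, one at a time, both in random order. This takes at most $n/2$ steps. With probability $\gamma(1-\gamma)$, we have $x\in\mathcal F$ and $y\notin\mathcal F$. In that case some step $(v,v')$ has $v\cup v'\in\mathcal F$ and $v'\notin\mathcal F$. Given the number of steps, each pair $(v',v\cup v')$ is, by symmetry, a uniformly random comparable pair from levels $k$ and $k+1$. So each step has this property with probability $\lambda_{k+1}(\mathcal F)-\gamma$. Thus $\gamma(1-\gamma)\leq\frac n2(\lambda_{k+1}(\mathcal F)-\gamma)$, which gives (\ref{expansion}).

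Now choose a uniform member of $U$, and add random new elements to it, one at a time, until it has size $k$. Let $\beta$ be the resulting distribution, so that $\lambda_U\preceq\beta$. Consider the contribution of $U_b=U\cap[n]^{(b)}$. After $d$ additions, its mass at a $(b+d)$-set $z$, divided by $\lambda_{b+d}(z)$, is
$$\frac{\binom nb}{|U|}\cdot\frac{|U_b\cap T|}{|T|},$$
where $T$ is the test defined by $z$. This differs from $|U_b|/|U|$ by at most $(n^{-2}|U_b|+\eta M)/|U|$. Further additions only average these ratios. Summing over $b$, we get for every $k$-set $z$ that
$$\left|\frac{\beta(z)}{\lambda_k(z)}-1\right|\leq n^{-2}+\frac{n\eta M}{\Lambda}\leq\frac1n.$$
Apply this to $\mathcal F$ and to its complement. With (\ref{expansion}), it gives
$$\beta(\mathcal F)\leq\gamma+\frac1n\min\{\gamma,1-\gamma\}\leq\lambda_{k+1}(\mathcal F).$$
Hence $\lambda_U\preceq\beta\preceq\lambda_{k+1}$. \hfill$\Box$

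\bigskip

\textbf{Proof of Theorem \ref{main}.} We first record some consequences of (\ref{margin}). Since $D_\mu(\mu_M)=2^n-\mu_MM$ and $D_\sigma(\mu_M)\leq2^n-M$, we have $\mu_M>\kappa$. Put
$$R=\left\lceil\frac{\mu_1+\varepsilon}{2}\right\rceil,\qquad H=R+7L.$$
The function $D_\sigma$ is $M$-Lipschitz, $D_\mu$ vanishes beyond $\mu_1$, and $2H\leq\mu_1+20L$. Therefore
\begin{equation}\label{margin2}
D_\sigma(t)-D_\mu(t)\geq20LM\qquad\text{for }\mu_M\leq t\leq2H.
\end{equation}
In particular $na_H\geq D_\sigma(2H)\geq M$. It follows that $H\leq K$, and that $|\mathcal C_j|\geq M/n^2$ for $j\leq H$.

\bigskip

\textbf{Step 1: the outer levels.} Let $\mu^*$ be a most frequent value in $\mu$. It occurs at least $M/(2K)\geq2F$ times. Write $\mu^*+\varepsilon$ as $2j^*+1$ or $2j^*+2$, so that $1\leq j^*\leq R$. By Proposition \ref{sampling}, there are $n$ disjoint $n^{-10}$-even subsets of $\mathcal C_{j^*}$, each of size $P=\lceil n^{-10}M\rceil$. We call them \emph{pools}, and reserve two of them for each $\ell>K$.

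Let $U$ and $U'$ be the traces of a pool on $A_{j^*}$ and $B_{j^*}$, and let $\ell>K$. Proposition \ref{domination} gives $\lambda_U\preceq\lambda_{A_\ell}$ and $\lambda_{B_\ell}\preceq\lambda_{U'}$. Multiply the two couplings by $a_\ell$. We obtain a flow along inclusions from $B_\ell$, through the columns of the pool, to $A_\ell$. It sends one unit through each set of $A_\ell\cup B_\ell$, and $a_\ell/P\leq1$ units through each column. By the integrality of flows, we can extend $a_\ell$ distinct columns of the pool by one set from $A_\ell$ and one from $B_\ell$ each, so that both levels are used up. (Flows through three layers are used in the same way to construct symmetric chain decompositions; compare \cite{Griggs77}.)

If $\mu^*+\varepsilon=2j^*+2$, do this with one pool for each $\ell>K$. The resulting chains are rank-symmetric. If $\mu^*+\varepsilon=2j^*+1$, attach only the sets of $A_\ell$ to columns of one pool, and only the sets of $B_\ell$ to columns of the other. In both cases we have covered all the outer levels by at most $2F$ chains of size $\mu^*$. Set these chains aside, and delete the same number of copies of $\mu^*$ from $\mu$.

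Let $\mathcal D_j$ be the set of remaining columns of height $j$, and let $\mathcal D=\bigcup_j\mathcal D_j$. We claim that every $\mathcal D_j$ is $n^{-6}$-even. Only $j=j^*$ needs checking. Let $T$ be a test in $A_i$ or $B_i$ with $i\leq j^*$, and put $\delta=|\mathcal C_{j^*}|/a_i\geq n^{-2}M/a_i$. The pools together contain at most $3nP|T|/a_i\leq4n^{-7}\delta|T|$ members of $T$, and their total density is at most $2n^{-7}\delta$. The claim follows. We still have $|\mathcal D_j|\geq n^{-11}M$ for every $j$.

\bigskip

\textbf{Step 2: assigning the sizes.} The remaining list has $|\mathcal D|$ terms $m$, and $\sum(m+\varepsilon)=2\sum_{c\in\mathcal D}h(c)$. So we can split each term as $m+\varepsilon=q^++q^-$, with $|q^+-q^-|\leq1$, in such a way that
$$\sum q^+=\sum q^-=\sum_{c\in\mathcal D}h(c).$$
Call the pairs $(q^+,q^-)$ \emph{demands}. Their entries lie between $2$ and $R$, so there are at most $3K$ different demands. A demand is \emph{frequent} if it occurs at least $n^3\Lambda$ times, and \emph{rare} otherwise. At least one demand is frequent.

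We assign one demand to each column of $\mathcal D$, starting as follows.
\begin{itemize}
\item Each occurrence of a rare demand goes to a column of height $\min\{q^+,q^-\}$.
\item For each frequent demand and each $1\leq j\leq\min\{q^+,q^-\}$, exactly $n^2\Lambda$ of its occurrences go to columns of height $j$.
\end{itemize}
Call these columns \emph{special}. There are at most $n^4\Lambda\leq2n^{-13}M$ of them, so there are enough columns of each height. Call the other columns of $\mathcal D$ \emph{ordinary}, and list them as $c_1,\dots,c_N$ in nondecreasing order of height. Give them the remaining demands, all of which are frequent, in nondecreasing order of $m$. Write $m(c)$, $q^+(c)$ and $q^-(c)$ for the numbers assigned to $c$.

The sizes of the ordinary columns arise from $\sigma$ by truncating at level $K$, which loses $2F$ in total, and then deleting at most $2F+n^4\Lambda$ terms. The total loss is less than $M$. So (\ref{margin2}) gives
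\begin{equation}\label{margin3}
\sum_{k=1}^N(|c_k|-t)_+-\sum_{k=1}^N(m(c_k)-t)_+\geq19LM\qquad\text{for }\mu_M\leq t\leq2H.
\end{equation}
Let $\mathcal Z$ consist of the last $\lceil n^{-11}M\rceil$ ordinary columns. They all have height $K$, since $|\mathcal D_K|=a_K\geq n^{-10}M$. For every $j\leq K$, at least $n^{-11}M/2$ ordinary columns outside $\mathcal Z$ have height $j$.

\bigskip

\textbf{Step 3: a plan for each half.} This step ignores the inclusion order. We describe it for the upper half, where the \emph{quota} of $c$ is $q(c)=q^+(c)$. The plan for the lower half is made in the same way from $q^-$. If $q^+=q^-$ for all columns, we use the same plan in both halves.

Represent $c\in\mathcal D$ by the \emph{cells} $(c,1),\dots,(c,h(c))$, where $(c,i)$ has level $i$. We shall transfer \emph{segments}, that is, runs of consecutive cells, from the tops of some columns to other columns. Cells keep their levels. A column is declared \emph{finished} only when it holds exactly $q(c)$ cells, and is never changed afterwards. An unfinished column always consists of its own first $j$ cells for some $j\geq1$. We call $j$ its \emph{current height} and $j-q(c)$ its \emph{excess}.

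We use two moves. In both, the receiver $c$ has current height $j$ and quota $q$, and the donors $c'$, $c''$ have current heights $j'$, $j''$. All these columns are unfinished.
\begin{description}
\item[(I)] If $j<q$ and $j'\geq q+L$, then $c$ may take the top $q-j$ cells of $c'$.
\item[(II)] If $j<q-L$, $j'\geq q$ and $j''\geq j'+2L$, then $c$ may take the top $q-j-L$ cells of $c'$ and the top $L$ cells of $c''$.
\end{description}
Either move finishes $c$. The total excess of the unfinished columns is zero at the start, and it remains zero.

A finished column consists of its own initial segment and at most two further segments. A \emph{link} is a pair of consecutive segments of a finished column. The conditions in (I) and (II) ensure the following.
\begin{description}
\item[(a)] In each link, the first level of the upper segment exceeds the last level of the lower segment by more than $L$.
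\end{description}
The \emph{tail} of a link is the set of levels occupied by its upper segment and by any later segment of the same finished column. Our aim is to finish all columns so that the following also holds.
\begin{description}
\item[(b)] Every tail that occurs is the tail of at least $\Lambda$ links.
\end{description}

The \emph{type} of a move is the tuple $(j,q,j')$ or $(j,q,j',j'')$. It determines the tails of the links that the move creates. Call a tuple with entries in $[K]$ \emph{admissible} if it satisfies the conditions of (I) or (II), and $q$ is the quota of a frequent demand. For given $j$ and $q$, there are at most $n^2$ admissible types.

\medskip

\emph{Preparation.} Perform a move of each admissible type $\Lambda$ times. The receivers are special columns with frequent demands, and Step 2 provides enough of them. The donors are previously unused ordinary columns outside $\mathcal Z$.

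Next, finish all remaining special columns. None of them has positive excess. Those with negative excess are finished by move (I), each with a previously unused ordinary donor of height $K$ outside $\mathcal Z$. If the demand of the receiver is frequent, the type of this move is admissible. If it is rare, the move transfers a single cell and creates the tail $\{K\}$. This tail is also created by any admissible type $(q-1,q,K)$. Every later move will have an ordinary receiver, and hence an admissible type. So (b) is now guaranteed.

Let $\mathcal W$ be the set of donors used so far. Then $|\mathcal W|\leq2n^4\Lambda\leq4n^{-13}M$. So there were enough donors of each height, and
\begin{equation}\label{W}
K|\mathcal W|\leq|\mathcal Z|\leq M.
\end{equation}

\emph{Helpers.} Call an ordinary column \emph{tall} if its original height $h(c)$ is at least $H$. The tall columns form a final part of the list $c_1,\dots,c_N$. Let $\mathcal H$ be the set of tall columns outside $\mathcal W$, and note that $\mathcal Z\subset\mathcal H$. By (\ref{margin3}) with $t=2H$ and by (\ref{W}), we have $\sum_{c\in\mathcal H}(h(c)-H)\geq9LM$. Hence
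$$\sum_{c\in\mathcal H}\left\lfloor\frac{h(c)-H}{3L}\right\rfloor\geq2M.$$
We give each of $c_1,\dots,c_{N-1}$ a \emph{helper}, which is a member of $\mathcal H$ later in the list.
\begin{itemize}
\item The columns that are not tall are distributed among the members of $\mathcal H$, with at most $\lfloor(h(c)-H)/(3L)\rfloor$ of them going to $c$.
\item The helper of a member of $\mathcal H$ is the next member of $\mathcal H$.
\item The tall columns in $\mathcal W$ get distinct helpers in $\mathcal Z$.
\end{itemize}
Each column will cost its helper at most $3L$ cells. So a column $c\in\mathcal H$ loses at most $h(c)-H+6L$ cells as a helper. Its current height therefore stays at least $R+L$ during this service, and is at least $R+4L$ whenever it starts to help a column.

\medskip

\emph{Finishing the ordinary columns.} We process $c_1,\dots,c_N$ in order. After its turn, a column is either finished or \emph{waiting}, which means that its excess is less than $-2L$. The turn of $c_k$ goes as follows.
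\begin{enumerate}
\item While the excess of $c_k$ is greater than $L$, finish a waiting column by move (I), with donor $c_k$.
\item If the excess of $c_k$ now lies in $[1,L]$, finish a waiting column by move (II), with $c'=c_k$ and with its helper as $c''$. This removes more than $L$ cells from $c_k$, so its excess becomes negative.
\item If the excess of $c_k$ now lies in $[-2L,-1]$, finish $c_k$ by move (I), with its helper as donor. If the excess is $0$, declare $c_k$ finished. Otherwise $c_k$ is waiting.
\end{enumerate}
These moves are legal. Indeed, a waiting column $c$ precedes $c_k$, so $m(c)\leq m(c_k)$ and $q(c)\leq q(c_k)+1$. This gives the required lower bounds on $j'$ in 1 and 2. In 2 we have $j'\leq R+L$ and $j''\geq R+4L$. In 3 the helper has current height at least $R+3L$. The helper loses at most $L+2L$ cells, as promised.

We must check that a waiting column exists whenever $c_k$ has positive excess. The total excess is zero, so it suffices to show that at such a moment $c_{k+1},\dots,c_N$ have nonnegative total excess.

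Suppose first that $c_k$ is not tall. Since $h(c_k)>q(c_k)$, the number $t=|c_k|$ satisfies $\mu_M\leq m(c_k)<t\leq2H$. The columns are ordered by size, so (\ref{margin3}) gives
$$\sum_{l>k}(|c_l|-m(c_l))\geq\sum_{l=1}^N(|c_l|-t)_+-\sum_{l=1}^N(m(c_l)-t)_+\geq19LM.$$
As $h(c)-q(c)\geq(|c|-m(c)-1)/2$, these columns originally had total excess at least $9LM$. They have lost at most $M$ cells in the preparation and at most $3LM$ cells as helpers. So their total excess is still positive.

Suppose now that $c_k$ is tall. Each later column in $\mathcal H$ has excess at least $L$. The other later columns lie in $\mathcal W$, and by (\ref{W}) their total excess is at least $-|\mathcal Z|$. If there is any such column, then all of $\mathcal Z$ comes after $c_k$. So the total excess is again nonnegative.

Finally, consider the turn of $c_N$. Its excess is minus the total excess of the waiting columns, and so is greater than $2L$ as long as any column is waiting. Thus rule 1 finishes all the waiting columns and leaves $c_N$ with excess $0$. No helper is needed, and the plan is complete.

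\bigskip

\textbf{Step 4: turning the plans into chains.} Let $\pi$ be a random height-preserving permutation of $\mathcal D$. Identify the cell $(c,i)$ of the upper plan with the member of $\pi(c)$ in $A_i$, and the cell $(c,i)$ of the lower plan with the member of $\pi(c)$ in $B_i$. Every segment then becomes a chain.

For a tail $\Phi$ of either plan, consider all links of that plan with tail $\Phi$. Let $U_\Phi$ consist of the last cells of their lower segments, and $V_\Phi$ of the first cells of their upper segments. By (b), we have $|U_\Phi|=|V_\Phi|\geq\Lambda$. Each plan has at most $K^4$ tails. So by Proposition \ref{sampling} and a union bound, we can fix $\pi$ so that every $U_\Phi$ and every $V_\Phi$ meets each level in an $n^{-2}$-even family.

Consider the upper plan. All members of $V_\Phi$ have the same size $r$. By (a), all members of $U_\Phi$ have size at most $r-2d-2$. Proposition \ref{domination} gives
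$$\lambda_{U_\Phi}\preceq\lambda_{r-d-1}\preceq\lambda_{V_\Phi}.$$
If $S\subset U_\Phi$ and $\mathcal F$ is the up-set generated by $S$, then $|S|\leq|U_\Phi\cap\mathcal F|\leq|V_\Phi\cap\mathcal F|$. By Hall's theorem, there is a perfect matching from $U_\Phi$ to $V_\Phi$ along inclusions.

For every $\Phi$, replace the links with tail $\Phi$ by this matching. The segments are now joined into chains, one starting from the initial segment of each $c\in\mathcal D$. These chains partition the part of the upper half not covered in Step 1. We have only permuted the upper segments among links with equal tails. So, by downward induction along the links, the chain that starts from $c$ occupies exactly the levels of the finished column $c$ in the plan. In particular, it has $q^+(c)$ members.

The same argument, with inclusions reversed, applies to the lower half. The two chains belonging to $c$ start at the members of $\pi(c)$ in $A_1$ and $B_1$. Their union is therefore a chain of size $q^+(c)+q^-(c)-\varepsilon=m(c)$. Together with the chains of Step 1, these form the required partition.

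If every $\mu_i\equiv n+1\pmod2$, then every $\mu_i+\varepsilon$ is even. In that case the chains of Step 1 are rank-symmetric and the two plans coincide, so all the chains are rank-symmetric. \hfill$\Box$

\section{Chains of uniform size}

To apply Theorem \ref{main}, we need an estimate for $D_\sigma$. By Stirling's formula, for fixed $v\geq0$ the number of terms of $\sigma$ exceeding $vs$ is $(e^{-\pi v^2/4}+o(1))M$. Since $D_\sigma(0)=sM$ and $\int_0^\infty e^{-\pi v^2/4}\,dv=1$, we get
\begin{equation}\label{asymp}
D_\sigma(us)=(g(u)+o(1))sM,\qquad\text{where } g(u)=\int_u^\infty e^{-\pi v^2/4}\,dv,
\end{equation}
uniformly for $0\leq u\leq2$.

\bigskip

\textbf{Proof of Theorem \ref{uniform}.} For Conjecture \ref{conjF}, let $\mu$ consist of $M$ integers that differ by at most $1$ and sum to $2^n$. For Conjecture \ref{conjT}, take $M$ integers $q_i$ that differ by at most $1$ and sum to $\sum_ja_j=(2^n+\varepsilon M)/2$, and put $\mu_i=2q_i-\varepsilon$. These numbers sum to $2^n$ and are congruent to $n+1$ modulo $2$.

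In both cases, every $t$ between the smallest and the largest term satisfies $|t-s|\leq2$ and $D_\mu(t)\leq2M$. By (\ref{asymp}), $D_\sigma(t)=\Omega(\sqrt n\,M)$. So (\ref{margin}) holds for large $n$, and Theorem \ref{main} applies. \hfill$\Box$

\bigskip

\textbf{Proof of Corollary \ref{approx}.} We may assume that $n$ is large. Repeat the following operation $(\kappa+2)M$ times: subtract $1$ from a largest term and add $1$ to a smallest term. If at some point the terms differ by at most $1$, stop and apply Theorem \ref{uniform}.

Otherwise, let $\nu$ be the final list, and let $\min\nu\leq t\leq\max\nu$. No operation increases $D(t)$. Each operation decreases it by $1$, except possibly when the current maximum is already $\max\nu$ or the current minimum is already $\min\nu$. Each of these two situations occurs in at most $M$ operations, since every operation reduces the number of terms with the current maximum value and the number with the current minimum value. Hence $D_\nu(t)\leq D_\mu(t)-\kappa M$, and Theorem \ref{main} applies to $\nu$. In both cases the total change in the terms is at most $2(\kappa+2)M$. \hfill$\Box$

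\bigskip

\emph{Remark.} Consider the least number of edges in a spanning subgraph of the comparability graph of $2^{[n]}$ that has no independent set larger than $M$. This number was determined asymptotically in \cite{STW}. By Tur\'an's theorem and Theorem \ref{uniform}, for large $n$ it is exactly the number of edges in a disjoint union of $M$ cliques of sizes $\lfloor s\rfloor$ or $\lceil s\rceil$ on $2^n$ vertices.

\section{Short chains of arbitrary sizes}

In this section we deduce Theorem \ref{short} by grouping the given sizes into $M$ larger ones.

\bigskip

\textbf{Proof of Theorem \ref{short}.} Distribute the given integers into $M$ groups, possibly empty, so that the sum of the squares of the group totals $\nu_1,\dots,\nu_M$ is as small as possible. Let $x$ and $y$ be the smallest and largest totals, so that $x\leq s\leq y$. We claim that $y\leq2x$. If $y=s$, then all totals are equal. If $y>s$, then a group with total $y$ has at least two terms, and one of them, say $z$, is at most $y/2$. Moving $z$ to a group with total $x$ cannot decrease the sum of squares. Hence $x+z\geq y$, and the claim follows.

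For $t\in[x,2x]$, convexity gives $(\nu_i-t)_+\leq(\nu_i-x)(2x-t)/x$. Summing over $i$, and using $2x+st/x\geq2\sqrt{2st}$, we get
$$D_\nu(t)\leq M\,\frac{(s-x)(2x-t)}{x}\leq M(\sqrt{2s}-\sqrt t)^2.$$
We have $[x,2x]\subset[s/2,2s]$. So by (\ref{asymp}) and compactness, $\nu$ satisfies (\ref{margin}) for large $n$, provided that
\begin{equation}\label{numeric}
g(u)>(\sqrt2-\sqrt u)^2\qquad\text{for }1/2\leq u\leq2.
\end{equation}
Both sides of (\ref{numeric}) are convex. To verify it on an interval, it is therefore enough to find a tangent line of $g$ that exceeds the right side at both endpoints. The following three tangents do so; the values are rounded to four decimals.
$$\begin{array}{c|c|c|c|c|c}
\text{interval}&u_0&g(u_0)&g'(u_0)&\text{tangent at the ends}&\text{right side at the ends}\\ \hline
{[0.5,\,1]}&0.7&0.3803&-0.6806&0.5164,\ 0.1761&0.5000,\ 0.1716\\
{[1,\,1.4]}&1.2&0.1326&-0.3227&0.1971,\ 0.0680&0.1716,\ 0.0534\\
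{[1.4,\,2]}&1.7&0.0331&-0.1033&0.0641,\ 0.0021&0.0534,\ 0.0000
\end{array}$$

Theorem \ref{main} now gives a partition into chains of sizes $\nu_1,\dots,\nu_M$, and we split each chain according to its group. If $n$ is odd and all the given integers are even, then every $\nu_i$ is even, so the $M$ chains can be chosen rank-symmetric. We then split them without separating a set of size $r$ from the set of size $n-r$ in the same chain. \hfill$\Box$

\section{Open problems}

Our proof needs chains that are much longer than the jump $L$. The resulting value of $n_0$ is effective but very large, and we have not proved Conjectures \ref{conjF} and \ref{conjT} for the smaller values of $n$.

The full conjecture of Griggs also remains open. For partitions into $M$ chains, the remaining task is the following.

\begin{OQ}
Does the first conclusion of Theorem \ref{main} hold with $\kappa=0$?
\end{OQ}

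If $D_\mu(t)=D_\sigma(t)$ for an integer $t$, then every chain of size at least $t$ must meet each of the $t$ largest levels, and every shorter chain must lie inside them. When this happens for two nearby values of $t$, the chains of intermediate size have no room for long jumps, so our matching argument does not apply. A positive answer would have to use more than the normalized matching property, since Karpelevitch \cite{Karp} showed that the analogue of the conjecture of Griggs fails for general normalized matching posets.

\begin{thebibliography}{99}

\bibitem{AS} A. Ageev, M. Sviridenko, Pipage rounding: a new method of constructing algorithms with proven performance guarantee, \emph{J. Comb. Optim.} 8 (2004), 307--328.

\bibitem{BTK} N. G. de Bruijn, C. van Ebbenhorst Tengbergen, D. Kruyswijk, On the set of divisors of a number, \emph{Nieuw Arch. Wiskunde} 23 (1951), 191--193.

\bibitem{CVZ} C. Chekuri, J. Vondr\'ak, R. Zenklusen, Dependent randomized rounding via exchange properties of combinatorial structures, \emph{Proc. FOCS} (2010), 575--584. See also arXiv:0909.4348.

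\bibitem{Furedi} Z. F\"uredi, Problem session, \emph{Kombinatorik geordneter Mengen}, Oberwolfach, 1985.

\bibitem{GKPS} R. Gandhi, S. Khuller, S. Parthasarathy, A. Srinivasan, Dependent rounding and its applications to approximation algorithms, \emph{J. ACM} 53 (2006), 324--360.

\bibitem{Griggs77} J. R. Griggs, Sufficient conditions for a symmetric chain order, \emph{SIAM J. Appl. Math.} 32 (1977), 807--809.

\bibitem{Griggs88} J. R. Griggs, Problems on chain partitions, \emph{Discrete Math.} 72 (1988), 157--162.

\bibitem{Hoeffding} W. Hoeffding, Probability inequalities for sums of bounded random variables, \emph{J. Amer. Statist. Assoc.} 58 (1963), 13--30.

\bibitem{HLST1} T. Hsu, M. J. Logan, S. Shahriari, C. Towse, Partitioning the Boolean lattice into chains of large minimum size, \emph{J. Combin. Theory Ser. A} 97 (2002), 62--84.

\bibitem{HLST2} T. Hsu, M. J. Logan, S. Shahriari, C. Towse, Partitioning the Boolean lattice into a minimal number of chains of relatively uniform size, \emph{European J. Combin.} 24 (2003), 219--228.

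\bibitem{Karp} F. Karpelevitch, Aigner's majorization conjecture in quantitative group testing: counterexamples and eventual sufficiency for star forests, arXiv:2609.38284 (2026).

\bibitem{Lonc} Z. Lonc, Proof of a conjecture on partitions of a Boolean lattice, \emph{Order} 8 (1991).

\bibitem{STW} B. Sudakov, I. Tomon, A. Z. Wagner, Uniform chain decompositions and applications, \emph{Random Structures Algorithms} 60 (2022). arXiv:1911.09533.

\bibitem{TomonF} I. Tomon, On a conjecture of F\"uredi, \emph{European J. Combin.} 49 (2015), 1--12.

\bibitem{TomonL} I. Tomon, Improved bounds on the partitioning of the Boolean lattice into chains of equal size, \emph{Discrete Math.} 339 (2016), 333--343.

\bibitem{TomonSym} I. Tomon, Decompositions of the Boolean lattice into rank-symmetric chains, \emph{Electron. J. Combin.} 23(2) (2016), P2.53. arXiv:1509.07346.

\end{thebibliography}

\end{document}
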